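# Smooth partial regularity of every singular stratum in nonlinear obstacle problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Focardi, Geraci and Spadaro proved that, in the obstacle problem for a nonlinear variational energy, the $m$-th singular stratum is covered by countably many $C^1$ manifolds of dimension $m$. We prove that, for smooth data and every $m$, this stratum is locally contained in a single $C^\infty$ manifold of dimension $m$, outside a relatively open set of Hausdorff dimension at most $m-1$. For $1\le m\le n-2$ this is new even for the Laplacian. Under the original hypotheses, the whole top stratum lies locally in a $C^{1,\alpha}$ hypersurface, with the optimal exponent. The method also applies to fully nonlinear equations.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be open, $n\ge2$. We study the obstacle problem for the energy $\int_\Omega F(x,v,\nabla v)\,dx$ under the constraint $v\ge\psi$. Write $F=F(x,z,\xi)$ and
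$$\mathcal Lv=\operatorname{div}\big(F_\xi(x,v,\nabla v)\big)-F_z(x,v,\nabla v).$$

**Hypothesis (H).**

- $F\in C^{2,1}_{loc}$, and $F_{\xi\xi}$ is positive definite.
- $u,\psi\in C^{1,1}_{loc}(\Omega)$ and $u\ge\psi$. Moreover $\mathcal Lu\le0$ a.e., with equality a.e. in $\{u>\psi\}$.
- $\mathcal L\psi\le-c_0<0$ a.e., and $\operatorname{div}\big(F_\xi(\cdot,u,\nabla\psi)\big)\in C^{0,\alpha}_{loc}$ for some $\alpha\in(0,1)$.

The minimizers in the main theorem of Focardi, Geraci and Spadaro [FGS1, Theorem 3.8] satisfy (H). So do $C^{1,1}$ solutions for the area functional above a $C^{2,\alpha}$ obstacle with $\mathcal L\psi\le -c_0$.

Put $w=u-\psi$. By [FGS1, Theorem 3.8 and §4], which builds on [FGeS], the free boundary splits into a relatively open regular part, locally a $C^{1,\beta}$ hypersurface, and a singular part $S=\mathrm{Sing}(u)$. At each $a\in S$ there is a nonzero quadratic form $p_a\ge0$ with
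$$w(a+x)=p_a(x)+o(|x|^2).\tag{1.1}$$
The strata are
$$S_m=\{a\in S:\dim\{p_a=0\}=m\},\qquad 0\le m\le n-1 .$$
The conclusion of [FGS1] is that $S_m$ is covered by countably many $C^1$ manifolds of dimension $m$. Points of $S_0$ are isolated, so we only consider $m\ge1$.

### Previous results

For nonlinear energies and variable coefficients, [FGS2] and [AF] weaken the assumptions, but the covering manifolds remain $C^1$. More is known for special operators.

- For $\Delta w=\chi_{\{w>0\}}$, Caffarelli [C] proved $C^1$ covering. Colombo, Spolaor and Velichkov [CSV] improved this to $C^{1,\log^\varepsilon}$.
- For the same equation, Figalli and Serra [FS] covered $S_m$, up to dimension $m-1$, locally by a $C^{1,1}$ manifold, and also by countably many $C^2$ manifolds. Combined with the frequency gap of Franceschini and Savin [FrS], their result gives $C^{1,1}$ covering of all of $S_{n-1}$.
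- For $\Delta w=f\chi_{\{w>0\}}$ with smooth $f>0$, Franceschini and Zatoń [FZ], building on Figalli, Ros-Oton and Serra [FRS], covered $S$ locally by a $C^\infty$ hypersurface, up to dimension $n-2$. All lower strata belong to their exceptional set.
- For convex fully nonlinear equations $\mathcal G(D^2w)=\chi_{\{w>0\}}$, Savin and Yu [SY1, SY2] obtained $C^{1,1-\varepsilon}$ covering of each stratum outside a lower-dimensional set.

### The new result

We say that a set is *locally contained* in a manifold of some class if each of its points has a neighbourhood in which the set lies in one such manifold.

**Theorem 1.** Assume (H), and let $1\le m\le n-1$.

**(a)** The whole stratum $S_{n-1}$ is locally contained in a $C^{1,\alpha}$ hypersurface, with the same $\alpha$ as in (H).

**(b)** Let $k\ge2$ and $F,\psi\in C^{k,\alpha}_{loc}$; for $k=2$ this follows from (H). If $m=n-1$, assume that $k$ is even. Then there is a relatively closed set $G_m\subset S_m$ such that:

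1. $\dim_{\mathcal H}(S_m\setminus G_m)\le m-1$. If $m=1$, every point of $S_1\setminus G_1$ is isolated in $S$.
2. $G_m$ is locally contained in an $m$-dimensional $C^{k-1,\alpha}$ manifold.
3. For $a\in G_m$ there is a polynomial $P_a$ of degree at most $k$ with $w(x)=P_a(x)+O(|x-a|^{k+\alpha})$, uniformly for $a$ in compact subsets of $G_m$.

**(c)** If $F,\psi\in C^\infty$, there is a relatively closed $G_m\subset S_m$ that satisfies 1, satisfies 3 for every $k$, and is locally contained in an $m$-dimensional $C^\infty$ manifold.

To our knowledge, all three parts are new for nonlinear energies, including the area functional. For $m\le n-2$, part (c) is also new for the Laplacian: it replaces the countably many $C^2$ manifolds of [FS] by one $C^\infty$ manifold. For the Laplacian and $m=n-1$, part (c) is the covering theorem of [FZ]. Section 7 discusses optimality and improves the covering class in [SY2].

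**Method.** Harmonic functions and thin obstacle solutions appear as second blow-ups, as in [FS]. Nonnegative approximate solutions are used in [FRS, FZ]. Linearization by barriers and the use of frequency gaps appear in [SY1, SY2]. Blowing up at an extremal scale goes back to [Si, Se]. Our main new ingredients are the excess of Section 3 and Proposition 5. Together they produce approximate solutions of any order and codimension, with no frequency formula for the nonlinear equation.

## 2. A general theorem

Let $\mathcal F(M,\xi,z,x)$ be a function on $\mathrm{Sym}_n\times\mathbb R^n\times\mathbb R\times\Omega$. Write $\mathcal F[\varphi]=\mathcal F(D^2\varphi,\nabla\varphi,\varphi,x)$. We assume:

- **(A1)** $\mathcal F$ is continuous, and Lipschitz in $(\xi,z)$ uniformly on compact sets. The derivative $\mathcal F_M$ exists, is continuous and is positive definite.
- **(A2)** $0\le w\in C^{1,1}_{loc}(\Omega)$, and $\mathcal F[w]\le0$ a.e., with equality a.e. in $\{w>0\}$.
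- **(A3)** $S\subset\Omega$ is relatively closed. For $a\in S$, (1.1) holds with a nonzero quadratic form $p_a\ge0$, uniformly on compact subsets of $S$.

By (A3), $a\mapsto p_a$ is continuous. Hence each $S_m$ is locally compact.

Fix $1\le m\le n-1$. Write $x=(x',y)\in\mathbb R^m\times\mathbb R^{n-m}$ and
$$L=\{y=0\},\qquad \mathcal C_t=\{|x'|\le t,\ |y|\le t\},\qquad \|U\|_t=\max_{\mathcal C_t}|U| .$$
Let $\mathcal P_k$ be the polynomials of degree at most $k$. We define a class $\mathcal Q$ of model functions, and a closed set $Z(q)\subset L$ for each $q\in\mathcal Q$.

- If $m\le n-2$, $\mathcal Q$ consists of the polynomials depending only on $x'$, and $Z(q)=L\cap\{q=0\}$.
- If $m=n-1$, $\mathcal Q$ consists of the entire solutions of the thin obstacle problem that are even in $y$ and have polynomial growth. A solution is a continuous superharmonic function $q$ that is nonnegative on $L$ and harmonic outside $L\cap\{q=0\}$. It is $C^1$ up to $L$ from each side, and for even $q$ we have $\partial_y^+q\le0$ on $L$ [PSU, Ch. 9]. We set $Z(q)=L\cap\{q=\partial^+_yq=0\}$.

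Let $\Lambda$ be the set of degrees of the nonzero homogeneous elements of $\mathcal Q$. For $m\le n-2$, $\Lambda=\{0,1,2,\dots\}$. For $m=n-1$ we use the following known facts:
$$\Lambda\cap(0,2)=\{1,\tfrac32\}\quad\text{[ACS]},\qquad \Lambda\cap(2l,2l+1)=\emptyset\ \text{ for } l\in\mathbb N\quad\text{[FrS]}.\tag{2.1}$$
Also, $2$-homogeneous solutions are harmonic polynomials [GP], and $\Lambda\subset\frac12\mathbb Z$ if $n=2$, by separation of variables.

**Theorem 2.** Assume (A1)–(A3).

**(i)** Let $k\ge2$, $\alpha\in(0,1)$, $k+\alpha\notin\Lambda$ and $\mathcal F\in C^{k-2,\alpha}_{loc}$. Then there is a relatively closed $G_m\subset S_m$ with properties 1–3 of Theorem 1(b).

**(ii)** If $\mathcal F\in C^\infty$, the conclusion of Theorem 1(c) holds.

**(iii)** If $\mathcal F\in C^{0,\alpha}_{loc}$ is affine in $M$, $m=n-1$ and $k=2$, then (i) holds with $G_{n-1}=S_{n-1}$.

We need two standard properties of the model class.

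**Lemma 3.** Let $0\ne q\in\mathcal Q$.

(a) $\|q\|_t>0$ for all $t>0$. The quotient $\log\|q\|_t/\log t$ has limits $\lambda_0(q)$ as $t\to0$ and $\lambda_\infty(q)$ as $t\to\infty$. Both lie in $\Lambda$, and $\lambda_0\le\lambda_\infty$, with equality only if $q$ is homogeneous. In particular, if $\|q\|_t\le Ct^\beta$ for all $t>0$, then $\beta\in\Lambda$.

(b) $\dim_{\mathcal H}Z(q)\le m-1$.

*Proof.* For polynomials this is elementary. Let $m=n-1$.

For (a), positivity follows from analyticity off $L$. Let $H(t)$ be the mean of $q^2$ on $\partial B_t$. Almgren's frequency $N(t)=tH'(t)/(2H(t))$ is nondecreasing, and it is constant only for homogeneous $q$. It is bounded because $q$ has polynomial growth. Normalized blow-ups and blow-downs are nonzero homogeneous solutions of degrees $N(0^+)$ and $N(\infty)$; see [ACS] and [PSU, Ch. 9]. Since $|q|$ is subharmonic, these degrees are $\lambda_0$ and $\lambda_\infty$.

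For (b), the relative boundary of $L\cap\{q=0\}$ in $L$ has locally finite $\mathcal H^{n-2}$ measure [FoS]. In the relative interior, $\partial_y^+q$ is analytic by odd reflection. By uniqueness for the Cauchy problem, it does not vanish identically on any component. Its zero set therefore has dimension at most $n-2$. ∎

## 3. The excess

Fix $\gamma=k+\alpha$ and assume $\mathcal F\in C^{k-2,\alpha}_{loc}$. For $a\in S_m$ choose a matrix $T_a$ with
$$T_aT_a^t=\mathcal F_M(D^2p_a,0,0,a),\qquad T_aL=\{p_a=0\}.$$
It is unique up to right multiplication by $O(m)\times O(n-m)$, and locally it can be chosen continuously in $a$. Put
$$w_{a,r}(x)=r^{-2}w(a+rT_ax),$$
$$\mathcal F_{a,r}[\varphi](x)=\mathcal F\big(T_a^{-t}D^2\varphi\,T_a^{-1},\ rT_a^{-t}\nabla\varphi,\ r^2\varphi,\ a+rT_ax\big).$$
Then $w_{a,r}$ satisfies (A2) for $\mathcal F_{a,r}$.

For continuous $U\ge0$ define
$$\mathcal E(U,t)=\min_{P\in\mathcal P_k}\|U-P\|_t+\max_{|x'|\le t}\ \min_{|y|\le t}U(x',y).$$
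The *excess* is $E(a,r)=\mathcal E(w_{a,1},r)$. It does not depend on the choice of $T_a$, and it is continuous in $(a,r)$. Moreover
$$\mathcal E(w_{a,r},t)=r^{-2}E(a,rt),\qquad E(a,r)=o(r^2)\ \text{ uniformly on compact subsets of }S_m.\tag{3.1}$$

Given a compact $K\subset S_m$, fix $r_0>0$ with $a+T_a\mathcal C_{r_0}\subset\Omega$ for all $a\in K$. Set
$$\Theta(a,r)=\max_{r\le s\le r_0}s^{-\gamma}E(a,s).$$
Call a sequence $(a_j,r_j)\in K\times(0,r_0]$ *admissible* if $a_j\to a$ and $\Theta_j:=\Theta(a_j,r_j)\to\infty$. Then $r_j\to0$, and by (3.1)
$$\varepsilon_j:=\Theta_jr_j^{\gamma-2}=\max_{r_j\le s\le r_0}(r_j/s)^{\gamma-2}s^{-2}E(a_j,s)\longrightarrow0 .$$
For such a sequence we choose $T_{a_j}\to T_a$ and write
$$w_j=w_{a_j,r_j},\qquad \mathcal F_j=\mathcal F_{a_j,r_j},\qquad p=p_a\circ T_a .$$
Thus $p=\frac12\,y\cdot By$ with $B$ positive definite, and $w_j\to p$ locally uniformly. In particular, on any compact set disjoint from $L$ we have $w_j>0$ for large $j$.

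**Lemma 4.** On a bounded open set, let $f_j\to p$ in $C^2$ and let $\varphi_j$ be bounded in $C^2$. Then, uniformly,
$$\mathcal F_j[f_j+\varepsilon_j\varphi_j]=\mathcal F_j[f_j]+\varepsilon_j\big(\Delta\varphi_j+o(1)\big).\tag{3.2}$$
Suppose also that $V_j=(w_j-f_j)/\varepsilon_j$ is uniformly bounded.

- If $V_j-\varphi_j$ has a local minimum at $x_j$, then $\varepsilon_j^{-1}\mathcal F_j[f_j](x_j)+\Delta\varphi_j(x_j)\le o(1)$.
- If it has a local maximum at $x_j$ and $w_j(x_j)>0$, the same quantity is $\ge-o(1)$.

*Proof.* Formula (3.2) follows from the continuity of $\mathcal F_M$ and the choice of $T_a$. The variables $(\xi,z)$ contribute only $O(r_j\varepsilon_j)$.

By Bony's maximum principle [B], the a.e. relations in (A2) also hold in the viscosity sense. Apply them to $f_j+\varepsilon_j(\varphi_j+c_j)$, where the bounded constants $c_j$ are chosen so that this function touches $w_j$ at $x_j$. Then use (3.2). ∎

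## 4. Blow-up

Throughout this section we fix an admissible sequence and pass to subsequences freely. Statements about the $j$-th function are meant on any fixed compact set, for large $j$.

**Proposition 5.** There are smooth functions $\Phi_j(x)$ and $Y_j(x')\in\mathbb R^{n-m}$, and polynomials $P_j\in\mathcal P_k$, such that:

1. $\Phi_j\to p$ and $Y_j\to0$ in $C^\infty_{loc}$.
2. $\Phi_j\ge0$ and $\Phi_j(x',Y_j(x'))=0$.
3. $\mathcal F_j[\Phi_j]=o(\varepsilon_j)$ and $\Phi_j-P_j=o(\varepsilon_j)$, locally uniformly.
4. The functions $v_j=(w_j-\Phi_j)/\varepsilon_j$ satisfy $\limsup_j\|v_j\|_R\le CR^\gamma$ for all $R\ge1$.

If $k=2$, then $\Phi_j$ is a convex polynomial of degree two.

*Proof.* Fix $R\geq1$. For $P\in\mathcal P_k$ close to $p$ and $|x'|\le R$, the function $P(x',\cdot)$ is uniformly convex on $\{|y|\le R\}$ and has an interior minimum point $Y_P(x')$. Let $\mu_P(x')=P(x',Y_P(x'))$. By the implicit function theorem, $Y_P$ and $\mu_P$ are smooth in $(P,x')$, and they vanish for $P=p$. Furthermore
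$$\frac d{ds}\mu_{P+sQ}(x')=Q\big(x',Y_{P+sQ}(x')\big).\tag{4.1}$$

*Step 1: an intermediate scale.* Put
$$s_j=\Theta_j^{-1/(\gamma-2)},\qquad \tau_j=r_j/s_j,\qquad U_j=w_{a_j,s_j}.$$
Then $s_j\to0$ and $\tau_j^{\gamma-2}=\varepsilon_j$. By (A3), $\delta_j:=\|U_j-p\|_1\to0$. By (3.1),
$$\mathcal E(U_j,t)\le t^\gamma\qquad\text{for }\tau_j\le t\le1 .$$

Let $t_i=2^i\tau_j$ for $0\le i\le N$, where $t_N\in(\frac12,1]$. Let $\Pi^i\in\mathcal P_k$ be a best approximation of $U_j$ on $\mathcal C_{t_i}$. Its error is at most $\min(t_i^\gamma,\delta_j)$. Hence
$$\|\Pi^{i+1}-\Pi^i\|_t\le C(t/t_i)^k\min(t_i^\gamma,\delta_j)\qquad\text{for }t\ge t_i .$$
Note that $\min(t^\gamma,\delta)\le\delta^{\alpha/(2\gamma)}t^{k+\alpha/2}$. Summing over $i$, we find that $\Pi_j:=\Pi^0$ satisfies
$$\|U_j-\Pi_j\|_t\le Ct^\gamma\quad(\tau_j\le t\le\tfrac12),\qquad \|\Pi_j-p\|_1\le C\delta_j^{\alpha/(2\gamma)}\to0 .$$
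Set $\hat P_j=\tau_j^{-2}\Pi_j(\tau_j\,\cdot)$. Then
$$\|w_j-\hat P_j\|_R\le C\varepsilon_jR^\gamma\qquad\text{for }1\le R\le 1/(2\tau_j).\tag{4.2}$$
In particular $\hat P_j\to p$.

*Step 2: the minimum values.* The functions $\mu_{\Pi_j}$ are bounded in $C^{k+1}$ on the unit ball, and $\mu_{\hat P_j}=\tau_j^{-2}\mu_{\Pi_j}(\tau_j\,\cdot)$. Taylor's theorem gives polynomials $\pi_j(x')$ of degree at most $k$ with
$$\mu_{\hat P_j}=\pi_j+O(\tau_j^{k-1})=\pi_j+o(\varepsilon_j)\qquad\text{in }C^2_{loc}.$$
For $|x'|\le1$ we have $0\le\min_{|y|\le1}w_j(x',y)\le\varepsilon_j$. With (4.2), this gives $|\mu_{\hat P_j}|\le C\varepsilon_j$ there. So we may assume $\pi_j/\varepsilon_j\to\pi$.

*Step 3: the error in the equation.* We have $\mathcal F_{a_j,s_j}[\Pi_j]=\mathcal F\circ J_j$, where the maps $J_j$ converge in $C^\infty(\mathcal C_1)$ to the constant $(D^2p_a,0,0,a)$. Therefore
$$\big[D^{k-2}(\mathcal F\circ J_j)\big]_{C^{0,\alpha}(\mathcal C_1)}\to0 .$$
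Indeed, for $k=2$ the seminorm is at most $C\|DJ_j\|_1^\alpha$. For $k>2$, each term in the chain rule contains a derivative of $J_j$.

Since $\mathcal F_j[\hat P_j](x)=(\mathcal F\circ J_j)(\tau_jx)$, there are $h_j\in\mathcal P_{k-2}$ with
$$\mathcal F_j[\hat P_j]=h_j+o(\tau_j^{k-2+\alpha})=h_j+o(\varepsilon_j)\qquad\text{locally uniformly}.$$

We claim that $\|h_j\|_1\le C\varepsilon_j$. Fix a closed ball disjoint from $L$. Since $\mathcal P_{k-2}$ is finite dimensional, this ball contains balls $B_\rho(z_j)$ on which $h_j$ does not change sign and $|h_j|\ge c\|h_j\|_1$. Here $c,\rho>0$ are independent of $j$.

By (4.2), $V_j=(w_j-\hat P_j)/\varepsilon_j$ is bounded on these balls. So for a large fixed $b$, the function $V_j+b|x-z_j|^2$ has an interior minimum in $B_\rho(z_j)$, and $V_j-b|x-z_j|^2$ has an interior maximum. By Lemma 4, $h_j\le C\varepsilon_j$ at the first point and $h_j\ge-C\varepsilon_j$ at the second. This proves the claim, and we may assume $h_j/\varepsilon_j\to h$.

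*Step 4: correction.* Choose $P_*\in\mathcal P_k$ with
$$\Delta P_*=h,\qquad P_*(x',0)=\pi(x').$$
To find it, prescribe $P_*=\pi(x')$ and $\partial_nP_*=0$ on $\{x_n=0\}$, and solve recursively in powers of $x_n$.

Put $P_j=\hat P_j-\varepsilon_jP_*$. By (4.1) and Step 2,
$$\mu_{P_j}=\mu_{\hat P_j}-\varepsilon_j(\pi+o(1))=o(\varepsilon_j)\qquad\text{in }C^2_{loc}.$$
Define $Y_j=Y_{P_j}$ and $\Phi_j=P_j-\mu_{P_j}(x')$. Properties 1 and 2 are immediate. By (3.2),
$$\mathcal F_j[\Phi_j]=\varepsilon_j(h-\Delta P_*+o(1))=o(\varepsilon_j),$$
which gives 3. Property 4 follows from (4.2). If $k=2$, then $Y_j$ is affine and $\Phi_j$ is a positive definite quadratic form in $y-Y_j(x')$. ∎

Property 2 has two consequences that we use repeatedly:
$$v_j\le0\ \text{ on }\{w_j=0\},\qquad v_j(x',Y_j(x'))\ge0 .\tag{4.3}$$

Let $v$ and $\bar v$ be the lower and upper half-relaxed limits of $v_j$. That is, $v(x)$ is the infimum of $\liminf v_j(x_j)$ over sequences $x_j\to x$, and $\bar v(x)$ is the supremum of $\limsup v_j(x_j)$. Define
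$$q(x)=\begin{cases}v(x',0),& m\le n-2,\\[2pt] \tfrac12\big(v(x',y)+v(x',-y)\big),& m=n-1.\end{cases}$$

**Proposition 6.** Along a suitable subsequence, $q\in\mathcal Q$, $\|q\|_R\le CR^\gamma$ for $R\ge1$, and the following hold.

(a) If $m\le n-2$, then $v\in\mathcal P_k$ is harmonic, $\bar v=v$ off $L$, and $\bar v\le v^+$ on $L$.

(b) If $m=n-1$, then $v_j\to v$ locally uniformly, and $v-q\in\mathcal P_k$ is harmonic and odd in $y$.

(c) There is $c=c(n,k)>0$ such that, for all $0<t_0\le t$,
$$c\|q\|_t\le\liminf_j\frac{\mathcal E(w_j,t)}{\varepsilon_j},\qquad \limsup_j\ \sup_{t_0\le s\le t}\frac{\mathcal E(w_j,s)}{\varepsilon_j}\le2\|q\|_t .$$

We call $q$ a *blow-up* along the admissible sequence.

*Proof.* On compact sets disjoint from $L$, subtract the equations for $w_j$ and $\Phi_j$. Their Hessians are bounded, so $v_j$ solves a uniformly elliptic linear equation with bounded coefficients and right-hand side $o(1)$. By the Krylov–Safonov estimate [GT, §9.8], a subsequence converges locally uniformly off $L$. Thus $\bar v=v$ off $L$.

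Lemma 4 shows that $v$ is superharmonic in $\mathbb R^n$ and harmonic off $L$. With (4.3), it also shows that $\bar v$ is a viscosity subsolution of Laplace's equation wherever $\bar v>0$. Hence $\bar v^+$ is subharmonic. Writing $(\cdot)_{x,r}$ for the mean on $B_r(x)$, we obtain
$$\bar v^+(x)\le(v^+)_{x,r}=(v)_{x,r}+(v^-)_{x,r}\le v(x)+(v^-)_{x,r}.$$
Since $v^-$ is upper semicontinuous, letting $r\to0$ gives
$$v\le\bar v\le v^+\qquad\text{in }\mathbb R^n.\tag{4.4}$$

(a) When $m\le n-2$, the set $L$ is removable for locally bounded harmonic functions. A superharmonic function is the limit of its means on small balls, so $v$ coincides with the harmonic extension. The growth bound in Proposition 5 gives $v\in\mathcal P_k$.

(b) We first show that $v\ge0$ on $L$. Fix $x_0'$, put $z=y-Y_j(x')$, and let
$$O_j=\{|x'-x_0'|<1,\ 0<|z|<1\}.$$
Choose $b>0$ with $|v_j|\le b$ on $\overline{O_j}$ for large $j$, and set
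$$\varphi_j=b\big(-|x'-x_0'|^2-(n+1)|z|+nz^2\big).$$
By (4.3) and the choice of $b$, we have $\varphi_j\le v_j$ on $\partial O_j$. On each of the two components of $O_j$, $\Delta\varphi_j=2b+o(1)$. Lemma 4 excludes an interior minimum of $v_j-\varphi_j$. Therefore $v_j\ge\varphi_j$ on $\overline{O_j}$, and $v(x_0',0)\ge0$.

Now (4.4) gives $\bar v=v$ everywhere. So $v$ is continuous, the convergence is locally uniform, and $v$ is harmonic in $\{v>0\}$. Hence $v$ and its even part $q$ solve the thin obstacle problem. The odd part is harmonic by Schwarz reflection, and it lies in $\mathcal P_k$ by the growth bound.

(c) *Upper bound.* Let $Q=v$ in case (a), and $Q=v-q$ in case (b). In both cases $\limsup\|v_j-Q\|_t\le\|q\|_t$. So the competitor $P_j+\varepsilon_jQ$ bounds the first term of $\mathcal E(w_j,s)$ by $\varepsilon_j(\|q\|_t+o(1))$. The second term obeys the same bound, because
$$\min_{|y|\le s}w_j(x',y)\le\varepsilon_jv_j(x',Y_j(x'))$$
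and $\bar v\le q^+$ on $L$.

*Lower bound.* Pass to a subsequence along which $\mathcal E(w_j,t)/\varepsilon_j$ tends to its lower limit $\eta$. There are $Q_j\in\mathcal P_k$ with $\|v_j-Q_j\|_t\le\eta+o(1)$, and we may assume $Q_j\to Q$. Then $|v-Q|\le\eta$ on $\mathcal C_t\setminus L$, and by continuity on $\mathcal C_t$. By (4.3), $Q\ge-\eta$ on $L\cap\mathcal C_t$. Thus $q\ge-2\eta$ there.

For $|x'|\le t$, let $y_j$ minimize $w_j(x',\cdot)$ on $\{|y|\le t\}$. Then $y_j\to0$, and
$$v_j(x',y_j)\le w_j(x',y_j)/\varepsilon_j\le\eta+o(1).$$
Hence $q(x',0)\le\eta$. This proves the bound for $m\le n-2$.

For $m=n-1$ it remains to check that every $q\in\mathcal Q$ satisfies
$$\|q\|_t\le C(n,k)\Big(\min_{P\in\mathcal P_k}\|q-P\|_t+\max_{L\cap\mathcal C_t}|q|\Big).$$
By scaling take $t=1$. If this failed, a sequence with $\|q_i\|_1=1$ would converge uniformly on $\mathcal C_1$ to a nonzero polynomial that is even in $y$, harmonic, and zero on $L$. Such a polynomial has zero Cauchy data on $L$, a contradiction. ∎

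## 5. Where singular points accumulate

**Proposition 7.** Let $q$ be a blow-up along an admissible sequence with $a_j\equiv a$. Suppose that $b_j\in S$ and $x_j:=T_a^{-1}(b_j-a)/r_j\to\bar x$. Then $\bar x\in Z(q)$.

*Proof.* Since $w_j(x_j)=0$, we have $\bar x\in L$. By (4.3), $q(\bar x)=v(\bar x)\le0$.

By (A3) and the continuity of $b\mapsto p_b$,
$$w_j(x_j+h)=p(h)+o(1)|h|^2\qquad\text{uniformly for }|h|\le1 .$$
Hence, for large $j$,
$$x_j\text{ is the only zero of }w_j\text{ in }B_1(x_j)\cap\{x'=x_j'\}.\tag{5.1}$$

Suppose $\bar x\notin Z(q)$. We claim that, for some $\ell\in\mathbb R^{n-m}$ and $c>0$,
$$\bar v\le\ell\cdot y-c|y|\qquad\text{near }\bar x.\tag{5.2}$$
If $m\le n-2$, then $v(\bar x)<0$, and Proposition 6(a) gives (5.2) with $\ell=0$. If $m=n-1$, then $q(\bar x)=0$, so $\partial_y^+q(\bar x)<0$. By continuity $\partial_y^+q<0$ on $L$ near $\bar x$, which forces $q=0$ there. Thus $q\le-2c|y|$ near $\bar x$. Since $v-q$ is a polynomial divisible by $y$, (5.2) follows.

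Recall that $p=\frac12y\cdot By$. Take any $e\in\mathbb R^{n-m}$ with $|Be-\ell|<c/2$. Let $\sigma=(2m+1)/\Delta p$, and define
$$\Psi_j(x)=(1-\sigma\varepsilon_j)\,\Phi_j(x',y+\varepsilon_je)+\varepsilon_j|x'-x_j'|^2\ \ge0 .$$
Then $\varphi_j:=(\Psi_j-\Phi_j)/\varepsilon_j$ converges in $C^2_{loc}$ to
$$\varphi=Be\cdot y-\sigma p+|x'-\bar x'|^2,\qquad\text{and}\qquad\Delta\varphi=-1 .$$
By (5.2), for a small fixed $\rho>0$,
$$\varphi-\bar v\ge|x'-\bar x'|^2+\tfrac c2|y|-\sigma p>0\qquad\text{on }\partial B_\rho(\bar x).$$
So $v_j<\varphi_j$ on this sphere for large $j$. At a positive interior maximum of $v_j-\varphi_j$ we would have $w_j>\Psi_j\ge0$. Lemma 4 would then give $\Delta\varphi_j\ge-o(1)$ at that point, which is false. Hence $w_j\le\Psi_j$ in $B_\rho(\bar x)$, and so
$$w_j\big(x_j',\,Y_j(x_j')-\varepsilon_je\big)=0$$
for large $j$. Two different choices of $e$ contradict (5.1). ∎

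## 6. Proof of Theorem 2

Assume $\gamma=k+\alpha\notin\Lambda$, and define
$$G_m^\gamma=\{a\in S_m: E(a,r)=O(r^\gamma)\text{ as }r\to0\},\qquad X=S_m\setminus G^\gamma_m .$$

### Step 1. A dichotomy

*For every compact $K\subset S_m$ there are $M_0>0$ and $\rho\in(0,1)$ such that, for $a\in K$ and $0<r\le r_0$,*
$$\Theta(a,r)\ge M_0\quad\Longrightarrow\quad\Theta(a,\rho r)\ge2\,\Theta(a,r).\tag{6.1}$$

Otherwise there are $a_j\in K$ and $\bar r_j$ with $\Theta(a_j,\bar r_j)\to\infty$ and $\Theta(a_j,\bar r_j/j)<2\Theta(a_j,\bar r_j)$. Let $r_j\in[\bar r_j,r_0]$ attain the maximum that defines $\Theta(a_j,\bar r_j)$. A subsequence of $(a_j,r_j)$ is admissible, and
$$\mathcal E(w_j,1)=\varepsilon_j,\qquad \mathcal E(w_j,t)\le2\varepsilon_jt^\gamma\quad\text{for }1/j\le t\le r_0/r_j .$$
By Proposition 6(c), a blow-up satisfies $\|q\|_1\ge\frac12$ and $\|q\|_t\le Ct^\gamma$ for all $t>0$. Lemma 3(a) gives $\gamma\in\Lambda$, a contradiction.

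Iterating (6.1) shows that
$$G_m^\gamma\cap K=\{a\in K:E(a,r)\le M_0r^\gamma\text{ for all }0<r\le r_0\}.\tag{6.2}$$
In particular, $G^\gamma_m$ is relatively closed in $S_m$.

If $a\in X$, then $(a,r_j)$ is admissible for every sequence $r_j\to0$. By (6.1), there are $t_j\in[\rho,1]$ with $\mathcal E(w_j,t_j)\ge2\rho^\gamma\varepsilon_j$ for large $j$. Proposition 6(c) then gives:
$$\text{every blow-up at a point of }X\text{ is nonzero.}\tag{6.3}$$

### Step 2. Expansions and covering

Let $K\subset G_m^\gamma$ be compact. Using (6.2), we sum the differences of best approximations on dyadic cylinders, as in the proof of Proposition 5. This gives uniformly bounded polynomials $P_a\in\mathcal P_k$ and $r_1>0$ with
$$|w(x)-P_a(x)|\le C|x-a|^\gamma\qquad\text{for }a\in K,\ |x-a|\le r_1 .$$
This is property 3. Comparing $P_a$ and $P_b$ on $B_{|a-b|}(a)$ gives
$$|D^l(P_a-P_b)(a)|\le C|a-b|^{\gamma-l}\qquad\text{for }0\le l\le k,\ a,b\in K.\tag{6.4}$$
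By Whitney's extension theorem [St, Ch. VI], there is $W\in C^{k,\alpha}(\mathbb R^n)$ whose Taylor polynomial at each $a\in K$ is $P_a$. By (1.1), $\nabla W(a)=0$ and $D^2W(a)=D^2p_a$ for $a\in K$.

Given $a\in G_m^\gamma$, take $K$ to be a compact neighbourhood of $a$ in $G^\gamma_m$. Since $D^2W(a)$ has rank $n-m$, some $n-m$ first derivatives of $W$ have independent gradients at $a$. Near $a$, their common zero set is an $m$-dimensional $C^{k-1,\alpha}$ manifold containing $K$. This is property 2.

### Step 3. The dimension of $X$

Suppose $\mathcal H^s(X)>0$ for some $s>m-1$. By the density theorem for Hausdorff content [Fe, 2.10.19], there are $a\in X$, $c>0$ and $r_j\to0$ with
$$\mathcal H^s_\infty(X\cap B_{r_j}(a))\ge c\,r_j^s .$$
The sets $X_j=r_j^{-1}T_a^{-1}\big((X\cap B_{r_j}(a))-a\big)$ lie in a fixed ball $\overline B_R$, and their contents are bounded below by a positive constant.

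Let $q$ be a blow-up along $(a,r_j)$. By (6.3) and Lemma 3(b), the compact set $Z(q)\cap\overline B_R$ has open neighbourhoods of arbitrarily small $\mathcal H^s_\infty$ content. By Proposition 7, each such neighbourhood contains $X_j$ for large $j$. This is a contradiction, so $\dim_{\mathcal H}X\le m-1$.

### Step 4. Homogeneity of blow-ups

Let $a\in X$ and $0<\beta\notin\Lambda$. Put $e_i=2^{i\beta}E(a,2^{-i})$. Call a blow-up at $a$ *dyadic* if its radii are powers of $2$.

**Claim.** *If $(e_i)$ is bounded, every dyadic blow-up at $a$ has $\lambda_0\ge\beta$. Otherwise, every dyadic blow-up at $a$ has $\lambda_\infty\le\beta$.*

Let $q$ be a blow-up along $2^{-i_j}$, and let $l\in\mathbb Z$. By (6.3) and Proposition 6(c), for large $j$,
$$C^{-1}\,2^{l\beta}\frac{\|q\|_{2^{-l}}}{\|q\|_1}\le\frac{e_{i_j+l}}{e_{i_j}}\le C\,2^{l\beta}\frac{\|q\|_{2^{-l}}}{\|q\|_1},\qquad C=C(n,k).\tag{6.5}$$
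Every sequence $i_j\to\infty$ has a subsequence that yields a blow-up. Hence, for large $i$, $e_i>0$ and $e_{i+1}/e_i$ lies between two positive constants.

Moreover, there is $J$ such that
$$\max_{|l|\le J}e_{i+l}\ge2e_i\qquad\text{for all large }i.\tag{6.6}$$
Otherwise (6.5) would give a nonzero blow-up with $\|q\|_t\le Ct^\beta$ for all $t>0$, contrary to $\beta\notin\Lambda$.

By (6.6), the maximum of $e$ on an interval of large integers is attained within distance $J$ of an endpoint. So, for some $i_0$,
$$e_l\le C\max(e_i,e_{i'})\qquad\text{whenever }i_0\le i\le l\le i'.\tag{6.7}$$

If $(e_i)$ is bounded, (6.6) forces $e_i\to0$. Letting $i'\to\infty$ in (6.7) gives $e_l\le Ce_i$ for $l\ge i\ge i_0$. By (6.5), $\lambda_0\ge\beta$.

If $(e_i)$ is unbounded, take $i=i_0$ in (6.7). For large $i'$ we have $\max_{i_0\le l\le i'}e_l>Ce_{i_0}$, so $e_l\le Ce_{i'}$ for all $i_0\le l\le i'$. By (6.5), $\lambda_\infty\le\beta$. The claim is proved.

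It follows that $(\lambda_0,\lambda_\infty)\subset\Lambda$ for every dyadic blow-up $q$.

Now let $m=1$. Then $\Lambda$ is discrete, so $q$ is homogeneous. Thus $Z(q)$ is a cone of dimension zero, and $Z(q)\subset\{0\}$. Suppose $b_j\to a$ with $b_j\in S\setminus\{a\}$. Choose dyadic $r_j$ with $1\le|T_a^{-1}(b_j-a)|/r_j\le2$. Proposition 7 then gives a nonzero point of $Z(q)$, a contradiction. So $a$ is isolated in $S$.

This completes the proof of (i), with $G_m=G_m^\gamma$.

### Step 5. Proof of (ii)

By (2.1), the exponents $\gamma_l=2l+\frac12$, $l\ge1$, are not in $\Lambda$. Put $G_m=\bigcap_lG_m^{\gamma_l}$. This set is relatively closed, and property 1 passes to the countable union of the complements.

On a compact $K\subset G_m$, Step 2 applies for every $l$. The resulting polynomials are compatible, by uniqueness of Taylor expansions, and they satisfy (6.4) at every order $\gamma_l$. Whitney's $C^\infty$ extension theorem [Wh] gives one function $W\in C^\infty$ with all these jets. The implicit function argument of Step 2 now gives a $C^\infty$ manifold.

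### Step 6. Proof of (iii)

Here $m=n-1$, and $\gamma=2+\alpha\notin\Lambda$ by (2.1). Suppose $a\in X$, and let $q$ be a dyadic blow-up at $a$.

Since $E(a,r)=o(r^2)$, the Claim with $\beta=\frac74$ gives $\lambda_0\ge\frac74$. Also $\lambda_\infty\le\gamma<3$. By (2.1), $\lambda_0=\lambda_\infty=2$. So $q$ is a nonzero harmonic quadratic form, even in $y$ and nonnegative on $L$. It cannot vanish identically on $L$. By Proposition 6(b), $v\in\mathcal P_2$ is harmonic and
$$\Delta_{x'}v=\Delta_{x'}q>0 .\tag{6.8}$$

Let $\kappa=-\mathcal F(0,0,0,a)$. Since $\mathcal F$ is Hölder continuous and affine in $M$,
$$\mathcal F_{a,r}[\varphi]=\Delta\varphi-\kappa+O(r^\alpha)\quad\text{a.e. in }B_1\tag{6.9}$$
for $\varphi$ bounded in $C^{1,1}(B_1)$. As $r_j^\alpha=\varepsilon_j/\Theta_j=o(\varepsilon_j)$, we get $\Delta\Phi_j=\kappa+o(\varepsilon_j)$. In particular $\kappa=\Delta p>0$.

Set
$$H=|x'|^2-(n-1)y^2,\qquad I(r)=\int_{\partial B_1}(w_{a,r}-p)H .$$
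For small $r$, (1.1) shows that $B_1\cap\{w_{a,r}=0\}\subset\{H\ge0\}$. On this zero set $\Delta(w_{a,r}-p)=-\kappa$ a.e. In the rest of $B_1$ it is $O(r^\alpha)$, by (6.9). Since $H$ is harmonic and $2$-homogeneous, Green's identity gives
$$rI'(r)=\int_{B_1}H\,\Delta(w_{a,r}-p)\le Cr^\alpha .$$
Since $I(0^+)=0$, we obtain $I(r_j)\le Cr_j^\alpha=o(\varepsilon_j)$.

On the other hand, $w_j-p=\varepsilon_j(Q_j+o(1))$ uniformly on $\partial B_1$, where
$$Q_j=\varepsilon_j^{-1}(\Phi_j-p)+v\in\mathcal P_2 .$$
We have $\Delta Q_j\to0$. Also $\Delta_{x'}Q_j\ge\Delta_{x'}v$, because $\Phi_j$ is convex and $p$ does not depend on $x'$. For every $Q\in\mathcal P_2$,
$$\int_{\partial B_1}QH=c_n\big(n\Delta_{x'}Q-(n-1)\Delta Q\big),\qquad c_n>0 .$$
By (6.8), $\liminf I(r_j)/\varepsilon_j>0$. This contradiction shows that $X=\emptyset$. ∎

## 7. Proof of Theorem 1 and complements

**Proof of Theorem 1.** Write
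$$\mathcal Lv=A(x,v,\nabla v):D^2v+g(x,v,\nabla v),$$
where $A=F_{\xi\xi}$ and $g=\sum_i(F_{\xi_ix_i}+\xi_iF_{\xi_iz})-F_z$. Both are locally Lipschitz.

Expanding the divergence in the last condition of (H) shows that $A(x,u,\nabla\psi):D^2\psi\in C^{0,\alpha}_{loc}$. Hence $\psi\in C^{2,\alpha}_{loc}$ by [GT, Theorem 9.19]. Define
$$\mathcal F(M,\xi,z,x)=A(x,\psi+z,\nabla\psi+\xi):(M+D^2\psi)+g(x,\psi+z,\nabla\psi+\xi).$$
This function is affine in $M$, belongs to $C^{0,\alpha}_{loc}$, and satisfies (A1). It belongs to $C^{k-2,\alpha}_{loc}$ when $F,\psi\in C^{k,\alpha}_{loc}$. The function $w=u-\psi$ satisfies (A2).

The set $S$ is relatively closed in $\Omega$, because the regular part is relatively open in the free boundary. It remains to check that (1.1) is locally uniform. This is known [FGeS, §4]; we recall the argument, which is due to Weiss [We] and Monneau [M].

For $b\in S$, define $w_{b,r}$ using $T_b=A(b,\psi(b),\nabla\psi(b))^{1/2}$, and let $\kappa_b=-\mathcal L\psi(b)$. Both are continuous in $b$, and (6.9) holds locally uniformly in $b$. In particular $\Delta(p_b\circ T_b)=\kappa_b$. For a quadratic form $P\ge0$ with $\Delta P=\kappa_b$, put
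$$V=w_{b,r}-P,\qquad \mathcal M(r)=\int_{\partial B_1}V^2,\qquad \mathcal W(r)=\int_{B_1}|\nabla V|^2-2\mathcal M(r).$$
On $\{w_{b,r}=0\}$ we have $x\cdot\nabla V=2V$ and $V\Delta V\ge0$ a.e. Elsewhere $\Delta V=O(r^\alpha)$. Moreover $\mathcal W(0^+)=0$, since $V$ converges in $C^1$ to a harmonic quadratic form. Hence
$$r\mathcal W'\ge-2\int_{B_1}(x\cdot\nabla V-2V)\Delta V\ge-Cr^\alpha,\qquad r\mathcal M'=2\mathcal W+2\int_{B_1}V\Delta V\ge-Cr^\alpha .$$
So $\mathcal M(r)+Cr^\alpha$ is nondecreasing.

Given $a\in S$ and $\delta>0$, take $P=(\kappa_b/\kappa_a)\,p_a\circ T_a$. Choose $r$ with $\mathcal M(r)+Cr^\alpha<\delta^2$ for $b=a$. The same inequality holds for $b\in S$ near $a$. By monotonicity,
$$\|w_{b,s}-p_b\circ T_b\|_{L^2(\partial B_1)}\le2\delta$$
for these $b$ and all $s\le r$. The uniform Lipschitz bound on $w_{b,s}$ and a finite covering give (A3).

Theorem 1 now follows from Theorem 2, since $k+\alpha\notin\Lambda$ whenever $m\le n-2$ or $k$ is even. ∎

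**Odd $k$ in the top stratum.** By [SY2], every positive integer is isolated in $\Lambda$. So for odd $k$ and $m=n-1$, Theorem 1(b) holds after decreasing $\alpha$.

**Fully nonlinear equations.** Let $w\ge0$ solve $\mathcal G(D^2w)=\chi_{\{w>0\}}$. Assume, as in [SY1, SY2], that $\mathcal G\in C^{1,\alpha}$ is convex and uniformly elliptic, with $\mathcal G(0)=0$. The $C^{1,1}$ bound and the uniform expansion (1.1) are known in this setting; see [SY1] and [SY2, §2].

Theorem 2 applies to $\mathcal F=\mathcal G-1$ with $k=3$. Outside a set of dimension at most $m-1$, it gives $C^{2,\alpha}$ manifolds for $m\le n-2$, and $C^{2,\beta}$ hypersurfaces for $m=n-1$ and some $\beta>0$. If $\mathcal G$ is smooth, it gives $C^\infty$ manifolds for every $m$.

**The class $C^{k-1,\alpha}$ is optimal.** Let $\Gamma$ be the graph of any $\zeta\in C^{k-1,\alpha}(\mathbb R^m;\mathbb R^{n-m})$. At points $a\in\Gamma$, the function $V=|y-\zeta(x')|^2$ has polynomial expansions with error $O(|x-a|^{k+\alpha})$, locally uniformly. As in Step 2 of Section 6, there is locally a function $W\in C^{k,\alpha}$ with
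$$|W-V|\le C\operatorname{dist}(\cdot,\Gamma)^{k+\alpha}.$$
In a small ball centred on $\Gamma$, we have $W\ge0$, $\{W=0\}=\Gamma$ and $\Delta W\ge c_0>0$. So $u=0$ satisfies (H) with $F=|\xi|^2/2$ and $\psi=-W$, and $S_m=\Gamma$.

A relatively open subset of $\Gamma$ of dimension at most $m-1$ is empty. Since $\zeta$ is arbitrary, the Hölder exponents of the manifolds in Theorem 1(a) and (b) cannot be increased.

**The bound $m-1$ cannot be lowered in general.** The Appendix of [FS] constructs solutions of $\Delta w=\chi_{\{w>0\}}$ with an $(m-1)$-dimensional set of anomalous points in a lower stratum $S_m$. Property 3 fails at those points for every $\alpha>0$.
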